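\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\bR{\mathbb R}\def\ft{\mathfrak t}\def\mB{\mathcal B}\def\mE{\mathcal E}
\def\bfc{\mathbf c}\def\cg{\check g}\def\eps{\varepsilon}
\DeclareMathOperator{\Ric}{Ric}\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Toric Einstein metrics on $S^2\times S^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Einstein metrics, toric $5$--manifolds, Sasaki--Einstein metrics, harmonic maps}
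\subjclass{Primary 53C25; Secondary 58E20}

\begin{abstract}
We classify the Einstein metrics with an isometric $3$--torus action on $S^2\times S^3$, on the twisted $S^3$--bundle over $S^2$, and on their orbifold analogues. Every such metric is a Riemannian Kerr--de Sitter metric or a limit of these, and is given by a closed formula. A torus action preserves at most one Einstein metric up to scale and equivariant diffeomorphism, and an elementary condition on its four weights decides whether there is one. No contact, Sasaki or curvature hypothesis is made. In particular, the Sasaki--Einstein metrics $Y^{p,q}$ and $L^{a,b,c}$ are the only Einstein metrics invariant under their torus actions.
\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to find all the Einstein metrics on simply connected toric $5$--manifolds whose orbit space is a quadrilateral. Many examples are known: the homogeneous metrics of Wang--Ziller~\cite{WZ}, the metrics of Hashimoto--Sakaguchi--Yasui~\cite{HSY}, the Sasaki--Einstein metrics $Y^{p,q}$ and $L^{a,b,c}$ of~\cite{GMSW,CLPP,MS}, and the further examples of~\cite{CLPP2}. Legendre~\cite{Leg} proved that there are no other {\it Sasaki} examples. She showed that a toric Sasaki metric of constant scalar curvature whose moment cone has four facets is obtained by separation of variables from two polynomials of degree at most three. Her argument uses the reduction of the problem to a scalar equation, that of Abreu, whose solutions are unique by convexity. For a general Riemannian metric the Einstein equation is a system, and this argument is not available.\\

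The spaces we consider are the following. Indices are taken modulo $4$. Let
$$Z=S^3\times S^3=\{z\in\mathbb C^4\;|\;|z_1|^2+|z_3|^2=|z_2|^2+|z_4|^2=1\}.$$
A {\it weight vector} is an element $c\in[0,\infty)^4$ with no two consecutive entries equal to zero. We denote by $M_c$ the quotient of $Z$ by the flow $z_i\mapsto e^{\sqrt{-1}\,c_it}z_i$. For integer weights this is an orbifold with an action of $T^3$. Every closed simply connected $5$--manifold with $b_2=1$ and an effective $T^3$--action arises in this way~\cite{Oh}. Invariant metrics will be called {\it toric}. They also make sense for irrational $c$, see \S\ref{sectActions}.

\begin{problem}\label{prob}
For which $c$ does $M_c$ carry a toric Einstein metric? How many are there, and can they be written down?
\end{problem}

The analogous question in dimension four has been studied by Liu~\cite{Liu} under a curvature assumption, and recently without it by Li--Sun~\cite{LS2}, Broder--Lafuente~\cite{BL} and Chen--Dong~\cite{CD}. The closest result to ours is the uniqueness theorem of~\cite{BL} for $S^2\times S^2$ and $\mathbb{CP}^2\#\overline{\mathbb{CP}}{}^2$. It is obtained by showing that a half of the Weyl tensor has a repeated eigenvalue and then using the classification of Hermitian Einstein surfaces. These tools are special to dimension four.

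Our answer to Problem~\ref{prob} is expressed in terms of the set
$$\mB=\Big\{\beta\in[0,1]^4\;\Big|\;\sum\beta_i=1,\ \ \beta_i+\beta_{i+1}>0\mbox{ for all }i\Big\},$$
which is a tetrahedron with four closed edges removed. To $\beta\in\mB$ we attach the weight vector $\bfc(\beta)$ defined by
\begin{equation}\label{cbeta}
\bfc_i(\beta)^2=\frac{\beta_i(1-\beta_i)^2}{(1-\beta_i-\beta_{i-1})(1-\beta_i-\beta_{i+1})},
\end{equation}
and a toric Einstein metric $g_\beta$ on $M_{\bfc(\beta)}$, given by formula~(\ref{gbeta}). For generic $\beta$ it is locally a Kerr--de Sitter metric in the form found by Chen--L\"u--Pope~\cite{CLP}. Our main result is that there are no others.

\begin{theorem}\label{mainTHEO}
Let $c$ be a weight vector. Up to scale, every toric Einstein metric on $M_c$ is isomorphic to $g_\beta$ for some $\beta\in\mB$ with $\bfc(\beta)$ proportional to $c$.
\end{theorem}

The problem thus becomes algebraic, and it can be solved completely.

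\begin{theorem}\label{weightTHEO}
For each weight vector $c$ there is at most one $\beta\in\mB$ with $\bfc(\beta)$ proportional to $c$. There is one if and only if
\begin{equation}\label{criterion}
c_i<c_{i-1}+c_{i+1}\quad\mbox{for every $i$ such that }c_{i+2}=0.
\end{equation}
\end{theorem}

A first geometric application is the classification in the smooth case.

\begin{corollary}\label{coroSmooth}
Let $T^3$ act smoothly and effectively on a closed simply connected $5$--manifold with $b_2=1$. If the weights of the action are, up to cyclic permutation, $(k,1,0,1)$ with $k\geq2$, there is no invariant Einstein metric. Otherwise there is exactly one up to scale and equivariant diffeomorphism, and it is one of the $g_\beta$.
\end{corollary}

A second application is that additional structure is forced by the weights alone. Part (i) below removes the Sasaki hypothesis from the classification in~\cite{Leg}.

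\begin{corollary}\label{coroSasaki}
Let $g$ be a toric Einstein metric on a manifold $M_c$, scaled so that $\Ric=4g$.
\begin{itemize}
\item[(i)] If all $c_i$ are positive and $c_1+c_3=c_2+c_4$, then $g$ is one of the Sasaki--Einstein metrics of~\cite{CLPP,MS}. In particular its cone is Calabi--Yau.
\item[(ii)] If $c_1=c_3$ or $c_2=c_4$, then $g$ has cohomogeneity at most one. If both equalities hold, $g$ is homogeneous.
\end{itemize}
\end{corollary}

To prove Theorem~\ref{mainTHEO} we do not compare two metrics with the same weights. We attach to a toric Einstein metric four {\it fluxes}, which are normalized volumes of the submanifolds $\{z_i=0\}$, and show in \S\ref{sectFlux} that they determine a point $\beta\in\mB$. In Section~\ref{sectSeparable} we check that $g_\beta$ has proportional fluxes. In Section~\ref{sectHarmonic} we deduce that the two metrics agree, although their weights are not known in advance to be the same. This is why irrational weights are needed even for Corollary~\ref{coroSmooth}.

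For Ricci-flat metrics, the last step corresponds to the uniqueness theorem with fixed rod lengths, which goes back to Mazur~\cite{Maz}, see also~\cite{HY,KL,LS1}. There the two orbit spaces are identified conformally by Weyl coordinates. These coordinates do not exist when the Einstein constant is non-zero, and the two quadrilaterals could have different conformal moduli. We identify them instead by a harmonic diffeomorphism for a suitable conformal metric, and combine Mazur's argument with the Bochner formulas of Schoen--Yau~\cite{SY1} for its Jacobian.

\section{Toric Einstein $5$--manifolds -- a quick survey}

\subsection{Torus actions and labeled quadrilaterals}\label{sectActions}

Let $c$ be a weight vector. Put $\ft=\bR^4/\bR c$ and let $u_1,\dots,u_4\in\ft$ be the images of the standard basis. Two consecutive $u_i$ are independent, and $\sum c_iu_i=0$ is the only relation up to scale. The orbit space $\Sigma=Z/T^4$ is a quadrilateral, and we regard its edge $F_i=\{z_i=0\}$ as labeled by $u_i$.

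The vector field generating the flow on $Z$ has no zero. A {\it toric metric} on $M_c$ is a smooth $T^4$--invariant positive semi-definite symmetric tensor on $Z$ whose kernel is spanned by this field. It induces a Riemannian metric on each local transversal, for which the $u_i$ are Killing fields. Curvature always refers to these transversals. For integer weights this is an invariant orbifold metric on $M_c$.

Let $g$ be a toric Einstein metric. Its Einstein constant is positive: otherwise $|u_1|^2$ would be subharmonic by Bochner's formula, hence constant, whereas it vanishes exactly on some edges. {\it From now on, Einstein metrics are normalized by $\Ric=4g$.}

We use the classical orthogonal transitivity argument. For $v_1,v_2,v_3,v\in\ft$ the functions $*(v_1^\flat\wedge v_2^\flat\wedge v_3^\flat\wedge dv^\flat)$ are constant by the Einstein equation, and they vanish over $\partial\Sigma$. So the distribution orthogonal to the orbits is integrable, and over the interior of $\Sigma$ there are angle coordinates in which
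$$g=\cg+G.$$
Here $\cg$ is a metric on $\Sigma$ and $G$ is a function with values in the inner products on $\ft$. Two toric Einstein metrics on $M_c$ are {\it isomorphic} if their pairs $(\cg,G)$ correspond under an isometry of $\Sigma$ preserving each edge. For integer weights, such an isometry lifts to an equivariant isometry of the unions of the principal orbits, and hence of their completions.

\subsection{The reduced Einstein equation}

Fix a volume element on $\ft$ and put
$$\rho=\sqrt{\det G},\qquad \Phi=\rho^{-2/3}G,\qquad S=\tfrac12G^{-1}dG,\qquad dv=\rho\,dA_{\cg}.$$
The map $\Phi$ takes values in $SL(3,\bR)/SO(3)$, which we endow with the non-positively curved metric $h=\frac14\tr(\Phi^{-1}d\Phi)^2$. The vertical and horizontal parts of $\Ric=4g$ are
\begin{gather}
\dv(\rho S)=-4\rho\,\mathrm{Id},\label{vertical}\\
K\cg-\Hess\log\rho-\tfrac13(d\log\rho)^2-\Phi^*h=4\cg,\label{horizontal}
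\end{gather}
where $K$ is the Gauss curvature of $\cg$. We write $\Delta=\dv\nabla$. Equation~(\ref{vertical}) is equivalent to
\begin{equation}\label{rhoPhi}
\Delta\rho=-12\rho,\qquad \dv(\rho\,\Phi^{-1}d\Phi)=0.
\end{equation}
The second equation says that $\Phi$ is critical for the conformally invariant energy $\int\rho|d\Phi|^2dA$.

\begin{lemma}\label{lemGamma}
In terms of the metric $\gamma=\rho^{-1/3}\cg$, equation~(\ref{horizontal}) reads
\begin{equation}\label{soliton}
\Phi^*h=(K_\gamma-2\rho^{1/3})\gamma-\Hess_\gamma\log\rho .
\end{equation}
Moreover $K_\gamma=\rho^{1/3}\big(K-2-\frac16|d\log\rho|^2_{\cg}\big)$.
\end{lemma}

\begin{proof}
Put $F=\log\rho$, so that $\cg=e^{F/3}\gamma$. By~(\ref{rhoPhi}), $\Delta_\gamma F=-|dF|^2_\gamma-12\rho^{1/3}$. The formulas for a conformal change give
\begin{align*}
\Hess_{\cg}F+\tfrac13dF^2&=\Hess_\gamma F+\tfrac16|dF|_\gamma^2\gamma,\\
K\cg=\big(K_\gamma-\tfrac16\Delta_\gamma F\big)\gamma&=\big(K_\gamma+\tfrac16|dF|^2_\gamma+2\rho^{1/3}\big)\gamma .
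\end{align*}
Both claims follow.
\end{proof}

\subsection{Behaviour at the boundary}\label{sectBoundary}

Changing the sign of the angle coordinates is an isometry. It extends over $\partial\Sigma$, and its fixed set is locally a smooth totally geodesic surface on which the involutions $\exp(\pi u_i)$ act as reflections. Thus $\cg$ and $G$ extend smoothly by reflection across the edges, which are geodesics meeting at right angles.

Let $d_i$ be the distance to $F_i$. Near a boundary point, choose a basis of $\ft$ which begins with the labels of the edges through that point. Since $u_i$ generates the rotations of period $2\pi$ about its zero set,
\begin{equation}\label{DGD}
G=D\,G'D .
\end{equation}
Here $D$ is diagonal, with entry $d_i$ for each of these labels and $1$ for the other basis vectors. The matrix $G'$ is smooth and positive definite up to the boundary, and along $F_i$ its row corresponding to $u_i$ is that of the identity matrix. It follows that near $\partial\Sigma$
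\begin{equation}\label{Sbound}
|S|\leq C|d\log\rho| .
\end{equation}
Let $\pi_i$ be the $G$--orthogonal projection onto $\bR u_i$. As one approaches an interior point of $F_i$, we also get
\begin{equation}\label{edgeLimits}
|u_i|\,|d\log\rho|\to1,\qquad \Big|\frac{\rho\, S(\nabla\rho)}{|d\rho|^2}-\pi_i\Big|\to0 .
\end{equation}

Let $w$ be a conformal map from $(\Sigma,\cg)$ onto the closed unit disc. Write $\cg=e^{2\nu}|dw|^2$ and $\delta=1-|w|$, and let $\sigma$ be the Euclidean distance to the set of the four vertices. By Schwarz reflection, $w$ is a smooth coordinate away from the vertices. At a vertex there is a smooth holomorphic coordinate $\zeta=\zeta_1+\sqrt{-1}\,\zeta_2$ in which the edges are the axes and $w$ is a M\"obius transform of $\zeta^2$. There $\rho/(\zeta_1\zeta_2)$ is a smooth positive function of $\zeta_1^2$ and $\zeta_2^2$, that is, of $\mathrm{Re}\,\zeta^2$ and $|\zeta^2|$.

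Consequently, in the coordinate $w$, the function $\rho$ is $C^{1,1}$ on the closed disc, $d\rho\neq0$ on the circle, and for $k\geq1$
\begin{equation}\label{discBounds}
\rho\asymp\delta,\qquad e^{2\nu}\asymp\sigma^{-1},\qquad |\nabla^k\nu|\leq C_k\sigma^{-k},\qquad|\nabla^k\log\rho|\leq C_k\delta^{-k}.
\end{equation}
Here $\asymp$ means that the ratio is bounded above and below by positive constants. Near $F_i$ we have
\begin{equation}\label{distEdge}
d_i\asymp\sigma^{-1/2}\dist(w,F_i),
\end{equation}
where $\dist$ is the Euclidean distance.

\subsection{Fluxes}\label{sectFlux}

On the level curves of $\rho$, including $\partial\Sigma$, consider the conformally invariant measure $\lambda=|d\rho|\,dl$.

\begin{definition}
The {\it fluxes} of $g$ are the positive numbers $A_i=\int_{F_i}\lambda$. We put
$$\beta_i(g)=1-\frac{3A_i}{A_1+A_2+A_3+A_4}.$$
\end{definition}

\begin{lemma}\label{lemFlux}
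For a toric Einstein metric on $M_c$ we have $\beta_i(g)\geq0$, with equality if and only if $c_i=0$. In particular $\beta(g)\in\mB$.
\end{lemma}

\begin{proof}
Let $\Vol=\int_\Sigma dv$. By~(\ref{rhoPhi}), $\sum A_j=12\Vol$, so we must compare $A_i$ with $4\Vol$. For non-zero $v\in\ft$ and $\omega\in\ft^*$, equation~(\ref{vertical}) gives
\begin{equation}\label{logNorm}
\rho^{-1}\dv(\rho\nabla\log|v|)=-4+2\frac{|(Sv)^\perp|^2}{|v|^2},\qquad
\rho^{-1}\dv(\rho\nabla\log|\omega|)\geq4,
\end{equation}
where $\perp$ denotes the component orthogonal to $v$. Integrate the first identity, with $v=u_i$, over $\{\rho\geq\eps\}$. By~(\ref{DGD}), (\ref{Sbound}) and dominated convergence,
$$\sum_{j\,:\,u_j\in\bR u_i}A_j=4\Vol-2\int_\Sigma\frac{|(Su_i)^\perp|^2}{|u_i|^2}\,dv .$$
So $A_i\leq4\Vol$.

Suppose that equality holds. Then no other label is parallel to $u_i$, and $(Su_i)^\perp=0$. Since $d(Gu_i)=2GSu_i$, the covector $Gu_i$ stays on a fixed line $\bR\omega$. For $j\neq i$, at an interior point of $F_j$, this covector is non-zero and annihilates $u_j$. Hence $\omega(u_j)=0$ for all $j\ne i$ and $\omega(u_i)\neq0$, which gives $c_i=0$.

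Conversely, if $c_i=0$ there is such a covector $\omega$. By~(\ref{DGD}), $|\omega|$ is smooth and positive near the interior of $F_j$ for $j\neq i$, and so is $d_i|\omega|$ near the interior of $F_i$. Integrating the second relation of~(\ref{logNorm}) gives $A_i\geq4\Vol$.
\end{proof}

\section{Separable metrics and quadrilaterals}\label{sectSeparable}

\subsection{Kerr--de Sitter metrics}

We start from the following local solution. It is the five-dimensional metric of~\cite{CLP}, written for the inverse of $G$; its curvature is computed in~\cite{HHOY}. For $v\in\ft$ we write $v^2=v\otimes v$.

\begin{proposition}\label{propCLP}\cite{CLP,HHOY}
Let $X$, $Y$ be cubic polynomials with leading coefficient $-1$. Assume that $\ell=Y-X$ has degree one and that its root $t_0$ is not a root of $X$. Let $V$ be a quadratic polynomial whose coefficients form a basis of $\ft$. Then the formulas
\begin{gather*}
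\cg=(x-y)\Big(\frac{dx^2}{4X(x)}-\frac{dy^2}{4Y(y)}\Big),\\
G^{-1}=\frac1{x-y}\Big(\frac{V(x)^2}{\ell(x)X(x)}-\frac{V(y)^2}{\ell(y)Y(y)}\Big)+\frac{\ell'\,V(t_0)^2}{X(t_0)\ell(x)\ell(y)}
\end{gather*}
define, where their denominators do not vanish, a pseudo-Riemannian metric with $\Ric=4g$. The determinant of $G$ is a constant multiple of $X(x)Y(y)$.
\end{proposition}

We now write this family in a form which survives the collision of roots. Fix $\beta\in\mB$. Put $c=\bfc(\beta)$, $\beta_{ij}=\beta_i+\beta_j$ and
$$(r_1,r_2,r_3,r_4)=(1-\beta_1,\ \beta_2,\ 1-\beta_3,\ \beta_4),\qquad R(t)=\prod_i(t-r_i).$$
Define two functions on $Z$ by
$$x=r_1|z_3|^2+r_3|z_1|^2,\qquad y=r_2|z_4|^2+r_4|z_2|^2 .$$
The functions $x$, $1-y$ and $x-y=\sum\beta_i|z_i|^2$ are positive on $Z$. Define two elements of $\ft$ by
$$v_0=\sum_i\frac{\sqrt{R(0)}\,c_i}{r_i}\,u_i,\qquad v_1=\sum_i\frac{\sqrt{R(1)}\,c_i}{1-r_i}\,u_i .$$
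Since $c_i/\sqrt{\beta_i}$ extends continuously to $\mB$, so do all these coefficients, and we use these extensions when some $\beta_i$ vanishes.

Write $|z_1|=\sin\theta$ and $|z_2|=\sin\varphi$. The metric $g_\beta$ is defined by
\begin{equation}\label{gbeta}
(x-y)\,g_\beta^{-1}=x\,\partial_\theta^2+(1-y)\,\partial_\varphi^2+\sum_i\frac{(1-\beta_i)\,u_i^2}{|z_i|^2}-\frac{v_0^2}{x}-\frac{v_1^2}{1-y}.
\end{equation}

\begin{proposition}\label{propModel}
For every $\beta\in\mB$, formula~(\ref{gbeta}) defines a toric Einstein metric on $M_{\bfc(\beta)}$, and $\beta(g_\beta)=\beta$.
\end{proposition}

\begin{proof}
{\bf Step 1.} Call $\beta$ generic if all $\beta_i$ are positive, $\beta_1\neq\beta_3$, $\beta_2\neq\beta_4$ and $\beta_1\beta_3\neq\beta_2\beta_4$. For such $\beta$ take
$$X=-t(t-r_1)(t-r_3),\quad Y=(1-t)(t-r_2)(t-r_4),\quad V=R(t)\sum_i\frac{c_iu_i}{t-r_i}.$$
Then $Y-X=(\beta_1\beta_3-\beta_2\beta_4)t+\beta_2\beta_4$, and $X$, $Y$ have no common root. The polynomial $V$ is quadratic because $\sum c_iu_i=0$, and its values $V(r_i)=R'(r_i)c_iu_i$ span $\ft$. So Proposition~\ref{propCLP} applies.

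We have $dx^2/4X=d\theta^2/x$ and $-dy^2/4Y=d\varphi^2/(1-y)$. Expand $V^2/(\ell X)$ and $V^2/(\ell Y)$ in partial fractions. The constant terms cancel each other, and the poles at $t_0$ cancel the last term of $G^{-1}$. With $\Pi=XY=-t(1-t)R$, what remains is
$$(x-y)G^{-1}=\sum_{X(a)=0}\frac{V(a)^2}{\Pi'(a)(x-a)}+\sum_{Y(b)=0}\frac{V(b)^2}{\Pi'(b)(y-b)}.$$
The roots $0$ and $1$ contribute $-v_0^2/x$ and $-v_1^2/(1-y)$. The root $r_i$ contributes
$$\frac{(r_i-r_{i-1})(r_i-r_{i+1})}{r_i(1-r_i)}\,\frac{c_i^2u_i^2}{|z_i|^2}=\frac{(1-\beta_i)u_i^2}{|z_i|^2}.$$
So~(\ref{gbeta}) is the metric of Proposition~\ref{propCLP}. It follows that
\begin{equation}\label{detG}
x(1-y)\,|z_1z_2z_3z_4|^2\det G^{-1}\quad\mbox{is constant on }\Sigma
\end{equation}
for generic $\beta$, and by continuity for all $\beta\in\mB$.

{\bf Step 2.} We show that this constant is not zero, by evaluating it at the vertex $z_1=z_2=0$. There $x=r_1$ and $y=r_2$. Let $\omega\in\ft^*$ take the values $0,0,c_4,-c_3$ on $u_1,\dots,u_4$. By~(\ref{gbeta}) the constant is a positive multiple of the value at the vertex of $(x-y)G^{-1}(\omega,\omega)$. This value is
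$$\frac{(1-\beta_3)(1-\beta_4)}{\beta_{12}\beta_{23}\beta_{41}}$$
multiplied by
$$\beta_3(1-\beta_3)\beta_{23}+\beta_4(1-\beta_4)\beta_{41}-\beta_{12}\big(\beta_2\beta_3(1-\beta_4)+\beta_1\beta_4(1-\beta_3)\big).$$
Using $\sum\beta_i=1$, the last expression equals $\beta_{34}^2(1-\beta_3)(1-\beta_4)$, which is positive.

{\bf Step 3.} Let $k_1=\partial_\theta^2+u_1^2/|z_1|^2+u_3^2/|z_3|^2$ be the tensor induced by the inverse of the round metric on the first sphere, and define $k_2$ in the same way. The first three terms on the right of~(\ref{gbeta}) add up to
\begin{equation}\label{smoothForm}
x\,k_1+(1-y)\,k_2+(\beta_3-\beta_1)(u_1^2-u_3^2)+(\beta_4-\beta_2)(u_2^2-u_4^2).
\end{equation}
So~(\ref{gbeta}) is a smooth quadratic form on the annihilator of the flow in $T^*Z$, and it depends continuously on $\beta$.

The form $k_1+k_2$ is positive definite there, and its determinant in the coordinates above is a constant multiple of $|z_1z_2z_3z_4|^{-2}\sum c_i^2|z_i|^2$. Comparing with~(\ref{detG}), we see that~(\ref{gbeta}) is non-degenerate at every point of $Z$. Its signature is therefore constant on the connected set $\mB\times Z$. For $\beta=(\frac12,0,\frac12,0)$ we have $v_0=v_1=0$, and the right side of~(\ref{gbeta}) is $\frac12k_1+k_2$. Hence $g_\beta$ is a toric metric for every $\beta$. It is Einstein by Step 1 and continuity.

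{\bf Step 4.} By~(\ref{detG}), $\rho=C\sqrt{x(1-y)}\sin\theta\cos\theta\sin\varphi\cos\varphi$. On $F_1=\{\theta=0\}$,
$$\lambda=\sqrt{\frac{x}{1-y}}\;\partial_\theta\rho\,d\varphi=C(1-\beta_1)\sin\varphi\cos\varphi\,d\varphi .$$
The other edges are similar, so $A_i=\frac C2(1-\beta_i)$. This gives $\beta(g_\beta)=\beta$.
\end{proof}

\subsection{The weights of a separable metric}

Let $\eta(t)=t\log t$, with $\eta(0)=0$. On the closed tetrahedron $\overline\mB$ define
$$\mE(\beta)=\sum_i\big(\eta(\beta_i)-2\eta(1-\beta_i)+\eta(\beta_i+\beta_{i+1})\big).$$
Multiplying~(\ref{cbeta}) by $\beta_{12}\beta_{23}\beta_{34}\beta_{41}$, we see that for $\beta_i>0$
\begin{equation}\label{gradient}
\frac{\partial\mE}{\partial\beta_i}=\log\bfc_i(\beta)^2+\mbox{a term independent of }i .
\end{equation}

\begin{lemma}\label{lemConvex}
The function $\mE$ has positive definite Hessian on each open face of $\overline\mB$ contained in $\mB$, including the interior.
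\end{lemma}

\begin{proof}
Let $a$ be tangent to the face at $\beta$, so that $\sum a_i=0$, and $a_i=0$ whenever $\beta_i=0$. The Hessian is
$$H=\sum_i\phi(\beta_i)a_i^2+\frac{(a_1+a_2)^2}{\beta_{12}\beta_{34}}+\frac{(a_1+a_4)^2}{\beta_{41}\beta_{23}},\qquad
\phi(t)=\frac1t-\frac2{1-t}=\frac{1-3t}{t(1-t)},$$
where the terms with $\beta_i=0$ are omitted. The function $\phi$ is strictly decreasing. Up to the dihedral symmetry of the indices there are two cases.

$(i)$ Suppose that $\frac13\leq\beta_{12}\leq\frac23$. Put
$$H_{12}=\phi(\beta_1)a_1^2+\phi(\beta_2)a_2^2-\phi(\beta_{12})(a_1+a_2)^2,$$
and define $H_{34}$ in the same way. Since $\phi(t)+\phi(1-t)=-1/(t(1-t))$,
$$H=H_{12}+H_{34}+\frac{(a_1+a_4)^2}{\beta_{41}\beta_{23}} .$$
If $\beta_1\beta_2=0$ then $H_{12}=0$. Otherwise $H_{12}$ has positive diagonal entries and determinant
$$\frac{4-6\beta_{12}}{(1-\beta_1)(1-\beta_2)\beta_{12}\beta_{34}}\geq0 .$$
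The same holds for $H_{34}$, so $H\geq0$.

Assume that $H=0$. Then $a_1+a_4=a_2+a_3=0$. If all $\beta_i$ are positive, one of $H_{12}$, $H_{34}$ is definite, and so $a=0$. If not, we may assume by symmetry that $\beta_3=0$. Then $a_3=a_2=0$ and $\beta_2>0$. So $0=H_{12}=(\phi(\beta_1)-\phi(\beta_{12}))a_1^2$ gives $a_1=0$, and again $a=0$.

$(ii)$ Suppose that $\beta_{12}>\frac23$ and $\beta_{41}>\frac23$. Then $\beta_2,\beta_3,\beta_4<\frac13$. We claim that
\begin{equation}\label{triangleForm}
\phi(\beta_2)a_2^2+\frac{(a_1+a_2)^2}{\beta_{12}\beta_{34}}\geq\frac{1-3\beta_2}{\beta_1(1-\beta_1)}\,a_1^2,
\end{equation}
with strict inequality if $\beta_2>0$ and $a_1\neq0$. For $\beta_2=0$ this is an equality. For $\beta_2>0$, the Cauchy--Schwarz inequality bounds the left side below by $a_1^2/(\phi(\beta_2)^{-1}+\beta_{12}\beta_{34})$, and
$$\beta_1(1-\beta_1)-(1-3\beta_2)\big(\phi(\beta_2)^{-1}+\beta_{12}\beta_{34}\big)=\beta_2\beta_{34}(3\beta_{12}-2)>0 .$$
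This proves the claim. Adding to~(\ref{triangleForm}) the same inequality with $2$ and $4$ exchanged, we obtain
$$H\geq\frac{3\beta_3}{\beta_1(1-\beta_1)}\,a_1^2+\phi(\beta_3)a_3^2 .$$
One of $\beta_2$, $\beta_3$ is positive, so $H>0$ if $a_1\neq0$. If $a_1=0$ and $a\neq0$, then $H\geq\sum_{i\neq1}\phi(\beta_i)a_i^2>0$.
\end{proof}

\section{Harmonic diffeomorphisms and fluxes}\label{sectHarmonic}

In this section $g_0$ and $g_1$ are toric Einstein metrics, possibly with different weights. We assume that their spaces $\ft$, with their volume elements, have been identified in such a way that the labels satisfy
$$u_i^1=m_iu_i^0,\qquad m_i>0 .$$
Objects attached to $g_k$ carry the index $k$.

\begin{proposition}\label{propCompare}
Suppose that $g_0$ and $g_1$ have the same fluxes $A_1,\dots,A_4$. Then there exist an isometry $f\colon(\Sigma,\cg_1)\to(\Sigma,\cg_0)$ preserving each edge and $L\in GL(\ft)$ such that $G_0\circ f=G_1(L\cdot,L\cdot)$ and $Lu_i^0=u_i^1$ for all $i$.
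\end{proposition}

\subsection{The comparison maps}

Identify each $(\Sigma,\cg_k)$ with the unit disc as in \S\ref{sectBoundary}, preserving orientation. Since the fluxes agree, there is an orientation preserving homeomorphism $\chi$ of the circle which takes each edge of $g_1$ to the corresponding edge of $g_0$ and carries $\lambda_1$ to $\lambda_0$. Both measures have positive Lipschitz densities, so $\chi$ is a $C^{1,1}$ diffeomorphism.

We extend $\chi$ to a $C^{1,1}$ diffeomorphism $f_*$ of the closed disc which is smooth in the interior and whose differential is conformal along the circle. To do so, write $w=\exp\sqrt{-1}(t+\sqrt{-1}\,\tau)$ near the circle, lift $\chi$ to $\bR$, and let $\chi_\tau$ be its mollification at scale $\tau$ by an even kernel. In these coordinates take $\chi_\tau(t)+\sqrt{-1}\,\tau\chi_\tau'(t)$ for small $\tau$, and extend this map to a diffeomorphism of the disc. We have
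\begin{equation}\label{fstar}
|\partial_{\bar w}f_*|\leq C\delta,\qquad d(\rho_0\circ f_*)=d\rho_1\ \mbox{ along the circle}.
\end{equation}

We need the existence theorem of Jost and Schoen, see \cite{JS} and \cite[Chapter 5]{Jost}. In the form we use, it states the following. Let a diffeomorphism be given between two compact Riemannian discs with smooth boundary, and assume that the target has convex boundary. Then there is a homeomorphism with the same boundary values and no larger energy which is a harmonic diffeomorphism in the interior.

For small $\eps>0$ put
$$U_\eps=\{\rho_0\circ f_*>\eps\},\qquad\Omega_\eps=\{\rho_1\geq\sqrt\eps\}\subset U_\eps .$$

\begin{lemma}\label{lemHarmonic}
There is an equicontinuous family of homeomorphisms $f_\eps$ of the closed disc, equal to $f_*$ outside $U_\eps$, whose restrictions to $U_\eps$ are harmonic diffeomorphisms onto $(\{\rho_0>\eps\},\gamma_0)$. In Euclidean terms,
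\begin{equation}\label{close}
\sup_{\partial\Omega_\eps}\big(\delta^{-1}|f_\eps-f_*|+|\nabla f_\eps-\nabla f_*|+\delta|\nabla^2f_\eps|\big)\to0\qquad\mbox{as }\eps\to0 .
\end{equation}
\end{lemma}

\begin{proof}
Write $\gamma_0=E|dw|^2$. By~(\ref{discBounds}), $E\asymp\delta^{-1/3}\sigma^{-1}$. Thus $E$ is integrable, and
\begin{equation}\label{Ebounds}
C^{-1}\delta^{-1/3}\leq E\leq C\delta^{-4/3},\qquad|\nabla^k\log E|\leq C_k\delta^{-k}\quad(k\geq1).
\end{equation}
The curvature of $\cg_0$ is bounded, so by Lemma~\ref{lemGamma} both $K_{\gamma_0}$ and $\Hess_{\gamma_0}\log\rho_0$ are negative near the circle. Hence $\{\rho_0\geq\eps\}$ has convex boundary, and the theorem of Jost and Schoen gives $f_\eps$. The energies of the $f_\eps$ are bounded by that of $f_*$, which is finite. Their Euclidean Dirichlet integrals are then bounded too. As they are homeomorphisms with the same boundary values, they are equicontinuous by the Courant--Lebesgue lemma.

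The function $\log E$ is subharmonic on a collar of the circle and tends to $+\infty$ at the circle. Compose it with a smooth convex non-decreasing function which is constant up to a large value and is the identity near $+\infty$, and extend the result by a constant. This gives a conformal metric $\hat\gamma$ on the open disc, of non-positive curvature and finite diameter, equal to $\gamma_0$ near the circle. By equicontinuity there is $\delta_0>0$ such that $f_*$ and all the $f_\eps$ map $\{\delta\leq\delta_0\}$ into the region where $\hat\gamma=\gamma_0$.

By~(\ref{fstar}) and~(\ref{Ebounds}), the tension field of $f_*$, for the flat metric on the source, has bounded Euclidean length. Its $\gamma_0$--length is therefore at most $C\delta^{-2/3}$. Let $\hat d$ be the $\hat\gamma$--distance between $f_\eps$ and $f_*$. The disc $(\{\rho_0\geq\eps\},\hat\gamma)$ has non-positive curvature and convex boundary, so its distance function is convex. As in~\cite{SY2}, it follows that
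$$\Delta\hat d\geq-C\delta^{-2/3}\quad\mbox{weakly on }U_\eps\cap\{\delta<\delta_0\},$$
for the flat Laplacian. The function $\hat d$ vanishes on $\partial U_\eps$ and is bounded independently of $\eps$. Since $\Delta(2\delta-\delta^{4/3})\leq-\frac49\delta^{-2/3}$, the maximum principle gives $\hat d\leq C\delta$. By the lower bound for $E$, near the circle
$$|f_\eps-f_*|\leq C\delta^{7/6},$$
with $C$ independent of $\eps$.

Now take points $p_\eps\in\partial\Omega_\eps$. The disc of radius $\delta(p_\eps)/2$ about $p_\eps$ lies in $U_\eps$. Dilate the source about $p_\eps$, and the target about $f_*(p_\eps)$, by the factor $1/\delta(p_\eps)$. Along a subsequence, the rescaled $f_*$ converge in $C^1$ to an invertible linear map, and the rescaled $f_\eps$ converge uniformly to the same map. By~(\ref{Ebounds}), constant multiples of the rescaled target metrics subconverge smoothly near the origin. Uniformly convergent harmonic maps converge smoothly in the interior, and~(\ref{close}) follows.
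\end{proof}

\subsection{Proof of Proposition~\ref{propCompare}}

The statement is symmetric in $g_0$ and $g_1$, so we may assume that
\begin{equation}\label{wlog}
\sum_iA_i\log m_i\leq0 .
\end{equation}
On $\Omega_\eps$ put
$$\Psi=\Phi_0\circ f_\eps,\qquad q=\frac{\rho_1}{\rho_0\circ f_\eps}.$$
Let $P>0$ be the Jacobian of $f_\eps$ and let $N=|\bar\partial f_\eps|^2$, both with respect to $\cg_1$ and $\cg_0$. Put
$$Q=P/q,\qquad\psi=\tfrac13\log P+\tfrac23\log Q,$$
so that $f_\eps^*dv_0=Q\,dv_1$. Finally, on the open edges let
$$s=\frac{|d\rho_1|_{\cg_1}}{|d\rho_0|_{\cg_0}\circ\chi}.$$
Since $\chi$ carries $\lambda_1$ to $\lambda_0$, this is the factor by which $\chi$ stretches arc length. We shall estimate
$$I_\eps=\int_{\Omega_\eps}\rho_1\big(|d\Phi_1|^2-|d\Psi|^2\big)dA$$
from above and from below.\\

\noindent{\bf Step 1. Boundary values.} By~(\ref{fstar}) and~(\ref{close}), $q\to1$ and $\delta|\nabla q|\to0$ uniformly on $\partial\Omega_\eps$. On this curve, $f_\eps$ changes $\delta$, $\sigma$ and the Euclidean distances to the edges by bounded factors. Also $P$ is the Euclidean Jacobian multiplied by $e^{2\nu_0\circ f_\eps-2\nu_1}$. By~(\ref{DGD}), (\ref{discBounds}), (\ref{distEdge}) and~(\ref{close}), the three functions
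\begin{equation}\label{bounded}
|\psi|,\qquad\delta|\nabla\psi|,\qquad\dist_h(\Psi,\Phi_1)
\end{equation}
are therefore bounded on $\partial\Omega_\eps$, uniformly in $\eps$.

At points of $\partial\Omega_\eps$ converging to an interior point of $F_i$ we have moreover
\begin{equation}\label{limits}
\psi\to\log s^2,\qquad\delta|\nabla\psi|\to0,\qquad\frac{\Psi(u_i^1,u_i^1)}{\Phi_1(u^1_i,u^1_i)}\to m_i^2s^2 .
\end{equation}
The first two limits follow from~(\ref{close}) and the conformality of $df_*$ along the circle. The third follows from~(\ref{edgeLimits}), which shows that $\Phi_k(u_i^k,u_i^k)$ is asymptotic to $\rho_k^{4/3}|d\rho_k|^{-2}$.\\

\noindent{\bf Step 2. Upper bound.} Let $\xi=\exp_{\Phi_1}^{-1}\Psi$ and let $n$ be the outward unit normal. The energy is convex along the geodesic homotopy from $\Phi_1$ to $\Psi$, and $\Phi_1$ satisfies~(\ref{rhoPhi}). Hence
$$I_\eps\leq-2\int_{\partial\Omega_\eps}\rho_1\,h(\partial_n\Phi_1,\xi)\,dl .$$
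The function $b_i(\Phi)=\frac12\log\Phi(u_i^1,u_i^1)$ is convex on $SL(3,\bR)/SO(3)$, so
$$h(\nabla b_i,\xi)\leq b_i(\Psi)-b_i(\Phi_1).$$
If a tangent vector $\dot\Phi$ is identified with $\frac12\Phi^{-1}\dot\Phi$, then $\nabla b_i$ is the trace-free part of $\pi_i$. By~(\ref{Sbound}) and~(\ref{edgeLimits}), the vector $-\rho_1\partial_n\Phi_1/|d\rho_1|$ is bounded, and its difference with $\nabla b_i$ tends to zero at the interior points of $F_i$. Using~(\ref{bounded}), (\ref{limits}) and dominated convergence, we obtain
\begin{equation}\label{upper}
I_\eps\leq2\sum_iA_i\log m_i+\int_{\partial\Sigma}\log(s^2)\,\lambda_1+o(1).
\end{equation}

\noindent{\bf Step 3. Lower bound.} In this step, norms, Laplacians and the curvatures $K_0$, $K_1$ refer to $\gamma_0$ and $\gamma_1$. Let $e_+=|\partial f_\eps|^2$ and $e_-=|\bar\partial f_\eps|^2$, normalized so that $J=e_+-e_-$ is the Jacobian and $|df_\eps|^2=2(e_++e_-)$. Then
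$$J=q^{1/3}P,\qquad e_-=q^{1/3}N,\qquad\psi=\log(J/q).$$
Where $e_\pm\neq0$, the Bochner formulas of~\cite{SY1} read $\Delta\log e_\pm=2K_1\mp2K_0J$. Hence
\begin{align*}
\Delta\log J&=\frac{e_+\Delta\log e_+-e_-\Delta\log e_-}{J}-\frac{e_+e_-}{J^2}\Big|\nabla\log\frac{e_+}{e_-}\Big|^2\\
&\leq2K_1-K_0|df_\eps|^2 .
\end{align*}
The inequality also holds in the interior of the zero set of $e_-$, and so everywhere by continuity.

Take the trace of~(\ref{soliton}) for $g_1$, and the trace of the pull-back of~(\ref{soliton}) for $g_0$. Since $f_\eps$ is harmonic, the trace of $f_\eps^*\Hess\log\rho_0$ is $\Delta\log(\rho_0\circ f_\eps)$. We get
\begin{align*}
|d\Phi_1|^2&=2K_1-4\rho_1^{1/3}-\Delta\log\rho_1,\\
|d\Psi|^2&=\big(K_0-2(\rho_0\circ f_\eps)^{1/3}\big)|df_\eps|^2-\Delta\log(\rho_0\circ f_\eps).
\end{align*}
In the difference, the curvatures appear in exactly the combination which bounds $\Delta\log J$. Therefore
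$$|d\Phi_1|^2-|d\Psi|^2\geq\Delta\psi+4\rho_1^{1/3}(P+2N-1).$$

Multiply by $\rho_1$ and integrate, noting that $\rho_1^{4/3}dA_{\gamma_1}=dv_1$. By Green's formula, (\ref{rhoPhi}) and Step 1,
\begin{align*}
\int_{\Omega_\eps}\rho_1\Delta\psi\,dA&=-12\int_{\Omega_\eps}\psi\,dv_1+\int_{\partial\Omega_\eps}\big(\psi\,\lambda_1+\rho_1\partial_n\psi\,dl\big)\\
&=-\int_{\Omega_\eps}(4\log P+8\log Q)\,dv_1+\int_{\partial\Sigma}\log(s^2)\,\lambda_1+o(1).
\end{align*}
The measures $dv_0$ and $dv_1$ both have total mass $\frac1{12}\sum A_i$, and the sets $f_\eps(\Omega_\eps)$ exhaust the disc. So $\int_{\Omega_\eps}(Q-1)dv_1\to0$. We conclude that
\begin{equation}\label{lower}
I_\eps\geq\mathcal D_\eps+\int_{\partial\Sigma}\log(s^2)\,\lambda_1+o(1),
\end{equation}
where
$$\mathcal D_\eps=\int_{\Omega_\eps}\big(8N+4(P-1-\log P)+8(Q-1-\log Q)\big)dv_1 .$$

\noindent{\bf Step 4. Equality.} The three terms in $\mathcal D_\eps$ are non-negative, and $\mathcal D_\eps\to0$ by~(\ref{wlog}), (\ref{upper}) and~(\ref{lower}). Let $f$ be the uniform limit of a sequence of the $f_\eps$. Since $\int N\,dv_1\to0$ and $\nu_0$ is bounded below, $f$ is holomorphic. Its boundary value is the homeomorphism $\chi$, so it is a M\"obius transformation taking edges to the corresponding edges. The harmonic maps $f_\eps$ then converge smoothly in the interior, and $P=Q=1$ for $f$. Thus $f$ is an isometry from $\cg_1$ to $\cg_0$, and $\rho_0\circ f=\rho_1$.

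Now $\Psi=\Phi_0\circ f$ and $\Phi_1$ both solve the second equation of~(\ref{rhoPhi}) for $(\cg_1,\rho_1)$. They are at bounded distance by~(\ref{DGD}). Put $B=\Phi_1^{-1}\Psi$ and $W=\Psi^{-1}d\Psi-\Phi_1^{-1}d\Phi_1$. Then $dB=\Phi_1^{-1}W^T\Psi$ and $d\tr B=\tr(BW)$, which gives Mazur's identity
$$\dv(\rho_1\nabla\tr B)=\rho_1\sum_{j=1,2}\tr\big(\Phi_1^{-1}W_j^T\Psi W_j\big)\geq0 .$$
Here $W_1$, $W_2$ are the components of $W$ in an orthonormal frame.

Let $\vartheta$ be the function of $\rho_1$ which is $0$ for $\rho_1\leq\eps^2$, is $1$ for $\rho_1\geq\eps$, and is affine in $\log\rho_1$ in between. Multiplying Mazur's identity by $\vartheta^2\tr B$ and integrating gives
$$\int\vartheta^2|\nabla\tr B|^2dv_1\leq4\sup(\tr B)^2\int|\nabla\vartheta|^2dv_1\leq\frac{C}{|\log\eps|}.$$
So $\tr B$ is constant. Then $W=0$, and $B$ is constant.

The endomorphism $B$ is self-adjoint and positive for $G_1$ at every interior point. Its positive square root $L$ satisfies $G_0\circ f=G_1(L\cdot,L\cdot)$. By~(\ref{DGD}), $\pm u_i^k$ are the only vectors whose $G_k$--length is asymptotic to $d_i$ along $F_i$. Hence $Lu_i^0=\pm m_iu_i^0$, and the sign is $+$ because $L$ is positive.\qed

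\section{Proof of the main results}

\subsection{Proof of Theorem~\ref{mainTHEO}}

Let $g$ be a toric Einstein metric on $M_c$, with labels $u_i$. By Lemma~\ref{lemFlux}, $\beta=\beta(g)$ lies in $\mB$, and $c'=\bfc(\beta)$ has the same zero entries as $c$. So there is a diagonal matrix with positive entries $m_i$ which maps $\bR c'$ to $\bR c$. It induces an isomorphism
$$\iota\colon\bR^4/\bR c'\to\bR^4/\bR c$$
which sends the labels $u_i'$ of $g_\beta$ to $m_iu_i$. We use $\iota$ to identify the two spaces.

By Proposition~\ref{propModel}, the fluxes of $g_\beta$ are proportional to those of $g$. Multiplying all the $m_i$ by a constant, we make them equal. Proposition~\ref{propCompare}, applied to $g_0=g$ and $g_1=g_\beta$, gives an isometry $f$ and a linear map $L$ with $Lu_i=m_iu_i$. The isomorphism $\iota^{-1}L$ sends each $u_i$ to $u_i'$. Hence $\bR c'=\bR c$ and $\iota^{-1}L$ is the identity. The conclusion of Proposition~\ref{propCompare} now says that $f$ is an isomorphism between $g_\beta$ and $g$.\qed

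\subsection{Proof of Theorem~\ref{weightTHEO}}

Let $\mB_c\subset\mB$ be the open face on which $\beta$ has the same zero entries as $c$. On its closure consider the continuous function
$$\mE_c(\beta)=\mE(\beta)-\sum_{c_i>0}\beta_i\log c_i^2 .$$
By~(\ref{gradient}), $\bfc(\beta)$ is proportional to $c$ if and only if $\beta$ is a critical point of $\mE_c$ on $\mB_c$. By Lemma~\ref{lemConvex} there is at most one such point. There is one if and only if no boundary point of $\mB_c$ minimizes $\mE_c$.

Let $\beta^0$ be a boundary point and let $\beta^0+a\in\mB_c$. As $t\to0^+$,
$$\mE_c(\beta^0+ta)=\mE_c(\beta^0)+\kappa\,t\log t+O(t),$$
and $\beta^0$ is not a minimum if $\kappa>0$. If $\beta^0$ is not a vertex of the tetrahedron, then $\kappa\geq\sum_{\beta_i^0=0}a_i>0$. If it is a vertex, say $\beta^0=(1,0,0,0)$, then $c_1>0$ and
$$\kappa=(a_2+a_3+a_4)-2(a_2+a_3+a_4)+(a_2+a_3)+(a_3+a_4)=a_3 .$$
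This is positive unless $c_3=0$.

Suppose then that $c_3=0$, so that $c_2,c_4>0$. The directions pointing into $\mB_c$ are the positive multiples of $a=(-1,p,0,1-p)$, $0<p<1$. The derivative of $\mE_c$ at $\beta^0$ in the direction $a$ is
$$2\Big(p\log\frac p{c_2}+(1-p)\log\frac{1-p}{c_4}+\log c_1\Big).$$
Its least value, attained at $p=c_2/(c_2+c_4)$, is $2\log\big(c_1/(c_2+c_4)\big)$. By convexity, $\beta^0$ is a minimum if and only if $c_1\geq c_2+c_4$. So a boundary minimum exists exactly when~(\ref{criterion}) fails.\qed

\section{Geometric applications}

\subsection{Smooth toric manifolds}

\begin{proof}[Proof of Corollary~\ref{coroSmooth}]
By Oh~\cite{Oh}, the orbit space of an effective $T^3$--action on a closed simply connected $5$--manifold is a polygon with $b_2+3$ edges, and the action is free over its interior. The isotropy groups along the edges are circles. Their primitive generators $u_i$ generate the lattice of the torus, any two consecutive ones are part of a basis, and they determine the action up to equivariant diffeomorphism.

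For $b_2=1$ there is a single primitive relation $\sum c_iu_i=0$, and we choose the signs of the $u_i$ so that $c_i\geq0$. The condition on consecutive generators becomes $\gcd(c_i,c_{i+1})=1$, and the manifold is $M_c$. If $c_3=0$, this forces $c_2=c_4=1$. So~(\ref{criterion}) fails exactly for the cyclic permutations of $(k,1,0,1)$ with $k\geq2$. The corollary now follows from Theorems~\ref{mainTHEO} and~\ref{weightTHEO} and Proposition~\ref{propModel}.
\end{proof}

\begin{rem}
The remaining weights with a zero entry are $(0,1,0,1)$ and $(1,1,0,1)$, up to cyclic permutation. The first corresponds to $\beta=(0,\frac12,0,\frac12)$ and to the product metric on $S^2\times S^3$. The second corresponds to $\beta=(\frac17,\frac37,0,\frac37)$ and to a metric on the twisted bundle.
\end{rem}

\subsection{Sasaki structures and extra symmetries}

\begin{proof}[Proof of Corollary~\ref{coroSasaki}]
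If the weights are positive and $c_1+c_3=c_2+c_4$, the manifold $M_c$ carries a toric Sasaki--Einstein metric by~\cite{CLPP,MS}. By Corollary~\ref{coroSmooth}, $g$ is equivariantly isometric to it. This proves (i).

For (ii), write $g=g_\beta$. The map $\bfc$ commutes with the exchange of the indices $1$ and $3$. So if $c_1=c_3$, Theorem~\ref{weightTHEO} gives $\beta_1=\beta_3$. Then $x$ is constant, and $v_0$, $v_1$ involve $u_1$ and $u_3$ only through their sum. By~(\ref{gbeta}) and~(\ref{smoothForm}), $g_\beta$ is invariant under the group $U(2)$ acting on $(z_1,z_3)$. The case $c_2=c_4$ is the same.
\end{proof}

\begin{rem}
We do not settle Problem~\ref{prob} for polygons with five or more edges. In particular, we do not know whether the toric Sasaki--Einstein metrics of Futaki--Ono--Wang~\cite{FOW} with $b_2\geq2$ are the only Einstein metrics invariant under their torus actions. Our argument needs an explicit family realizing all possible fluxes, and we have one only for quadrilaterals.
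\end{rem}

\end{document}
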